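\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\Ma}{\mathrm{Ma}}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jv}{\langle v\rangle}

\begin{document}
\title[Evaporation and condensation for the Boltzmann equation]{Evaporation and condensation problem for the Boltzmann equation with Knudsen layers of large amplitude}
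\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady flows of a hard-sphere gas next to walls which absorb molecules and emit a prescribed Maxwellian. The Knudsen layer at such a wall is fully nonlinear, and its solvability determines the boundary conditions of the compressible Euler system. Away from equilibrium, these conditions are known from the numerical work of Sone, Aoki and their collaborators. We construct the layers for evaporation at every Mach number up to $2/3$. We construct them for condensation at every temperature ratio, when the Mach number is at most $\sqrt{3/5}\approx0.77$ and, for all large pressures, when it is at least $3/\sqrt5\approx1.34$. In the remaining transonic ranges, existence is reduced to two nonexistence statements. For a channel with arbitrary wall temperatures and arbitrary distinct wall pressures, we construct solutions and justify their Euler limit, with two nonlinear layers, along subsequences. The proofs rest on a weighted $L^\infty$ estimate for large solutions which is uniform in the Knudsen number.
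\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem settings}
The steady states of a hard-sphere gas between two walls at $x=0$ and $x=1$ solve
\begin{equation}\label{BE}
v_1\pa_xF^\vep=\vep^{-1}Q(F^\vep,F^\vep),\qquad x\in(0,1),\quad v=(v_1,v_\perp)\in\R\times\R^2,
\end{equation}
where $\vep$ is the Knudsen number. We normalize the collision operator as $Q(f,f)=Q^+(f,f)-\nu_ff$, with
$$
Q^+(f,g)(v)=\frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\dd\sigma\dd v_*,\qquad \nu_f(v)=\int_{\R^3}|v-v_*|f(v_*)\dd v_*
$$
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The Maxwellian
$$
\CM_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-ue_1|^2/2\theta}
$$
has pressure $p=\rho\theta$ and Mach number $\Ma=|u|/\sqrt{5\theta/3}$. The walls emit Maxwellians $W_0,W_1$ at rest, with temperatures $\theta_0,\theta_1$ and pressures $p_0,p_1$:
\begin{equation}\label{BC}
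F^\vep(0,v)|_{v_1>0}=W_0,\qquad F^\vep(1,v)|_{v_1<0}=W_1.
\end{equation}

Diffusive reflection is the case in which $p_0,p_1$ adjust themselves so that no mass crosses the walls. In that case, for small $|\theta_1-\theta_0|$, Duan, Liu, Yang and Zhang \cite{DLYZ} justified the temperature jump condition derived by Coron \cite{Co}. Their Knudsen layers have size $\vep$ and solve a linear problem. Here the walls are made of the condensed phase of the gas, so that $p_0,p_1$ are prescribed saturation pressures. The layers then have size one, and they determine the boundary conditions of the fluid already at leading order.

Put $\|f\|_j=\sup_v\jv^j|f(v)|$, where $\jv=(1+|v|^2)^{1/2}$. Let $\CS$ be the set of nonnegative continuous functions on $\{v_1\ne0\}$ which depend only on $(v_1,|v_\perp|)$ and have $\|f\|_j<\infty$ for every $j$. Boundedness and convergence in $\CS$ refer to all these norms. A \emph{solution} on a closed interval $I$ is continuous on $I\times\{v_1\ne0\}$, is $C^1$ in $x$, takes values in a bounded subset of $\CS$, and satisfies the equation pointwise.

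\subsection{Euler approximation}
The fluxes
$$
\Phi(F)=(m,P,E)=\int_{\R^3}v_1\big(1,v_1,\tfrac12|v|^2\big)F\dd v
$$
of a solution are independent of $x$, and its entropy flux $\CH(F)=\int v_1F\log F\dd v$ is nonincreasing. For a local Maxwellian these statements are the steady Euler system and the entropy condition.

A Maxwellian with fluxes $(m,P,E)$, $m>0$, satisfies $2mu^2-\frac52Pu+E=0$, $\rho=m/u$ and $p=P-mu$. Hence at most two Maxwellians have the same fluxes. Since the equation is invariant under $F\mapsto\mu\lambda^3F(\mu x,\lambda v)$, it suffices to describe them for
$$
\CM_s=\CM_{[1,s,1]},\qquad \Phi_s=\Phi(\CM_s)=\big(s,\ s^2+1,\ \tfrac12s(s^2+5)\big),\qquad \Ma^2=\tfrac35s^2 .
$$
If $s^2\le1/3$ or $s^2=5/3$, no other Maxwellian has the fluxes $\Phi_s$. If $1/3<s^2<5/3$, there is a supersonic one, $\CM_s^*$, given by
\begin{equation}\label{conj}
u^*=\frac{s^2+5}{4s},\qquad p^*=\frac{3s^2-1}4,\qquad \frac{(u^*)^2}{\theta^*}=\frac{s^2+5}{3s^2-1}.
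\end{equation}
Every supersonic Maxwellian with $u>0$ is of this form up to scaling. The states $\CM_s^*$ and $\CM_s$ are the two sides of a standing shock, and
\begin{equation}\label{jump}
\CH(\CM_s^*)-\CH(\CM_s)=s\Delta(s^2),\qquad \Delta(y)=\frac32\log\frac4{3y-1}-\frac52\log\frac{y+5}{4y}.
\end{equation}
We have $\Delta(5/3)=0$ and $\Delta'(y)=-(3y-5)^2/[2y(y+5)(3y-1)]$. Thus $\Delta$ is positive and decreasing on $(1/3,5/3)$.

\subsection{Evaporation and condensation boundary conditions}
A fluid state $\CM=\CM_{[\rho,u,\theta]}$ can be matched to a wall emitting $W$ if one can solve the half-space problem
\begin{equation}\label{HS}
\left\{\begin{aligned}
&v_1\pa_xF=Q(F,F),\qquad x>0,\\
&F(0,v)|_{v_1>0}=W,\\
&F(x)\to\CM\ \text{ in }\CS\ \text{ as }x\to\infty .
\end{aligned}\right.
\end{equation}
Computations by Sone, Aoki and their collaborators, mostly for the BGK model, give the following picture when $W$ is a Maxwellian at rest; see \cite{ASY,BGS,So}.
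\begin{itemize}
\item \emph{Evaporation} ($u>0$). There is one pair $(p,\theta)$ for each $\Ma\le1$, and no solution for $\Ma>1$.
\item \emph{Subsonic condensation} ($u<0$, $\Ma<1$). There is one finite $p$ for each $(\Ma,\theta)$.
\item \emph{Supersonic condensation} ($u<0$, $\Ma>1$). There is a solution for every $p$ above a threshold. At the threshold, the state behind a standing shock is a state of subsonic condensation.
\end{itemize}
These relations serve as the boundary conditions of the Euler system at an interface.

\subsection{Main results}
The first theorem proves the existence part of this picture outside explicit transonic ranges. It also shows that, inside these ranges, the existence part follows from the nonexistence part.

\begin{theorem}\label{thm1}
Let $W$ be any Maxwellian at rest.
\begin{itemize}
\item[(i)] For every $\Ma\in(0,2/3]$ there are $p,\theta>0$ such that \eqref{HS} has a solution with $u>0$.
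\item[(ii)] For every $\theta>0$ and $\Ma\in(0,\sqrt{3/5}\,]$, the set $\CP(\Ma,\theta)$ of pressures $p$ for which \eqref{HS} has a solution with $u<0$ is a nonempty compact subset of $(0,\infty)$.
\item[(iii)] Let $\theta>0$ and $\Ma\ge3/\sqrt5$, and let $\Ma',\theta'$ be the Mach number and the temperature behind the standing shock. Then \eqref{HS} has a solution with $u<0$ for every
$$p>\frac4{5\Ma^2-1}\max\CP(\Ma',\theta').$$
\item[(iv)] Problem \eqref{HS} has a solution with $u>0$ and $1\le\Ma<1.65$. If it has none with $u>0$ and $\Ma>1$, then {\rm(i)} holds for all $\Ma\in(0,1]$. If the problem with $W$ replaced by $0$ has no solution with $u<0$ and $\Ma<1$, then {\rm(ii)} holds for all $\Ma\in(0,1)$ and {\rm(iii)} holds for all $\Ma>1$.
\end{itemize}
\end{theorem}

The second theorem shows that the layers \eqref{HS} govern the hydrodynamic limit in the channel. Write $\mathfrak Rv=(-v_1,v_\perp)$.

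\begin{theorem}\label{thm2}
Let $\theta_0,\theta_1>0$ and $p_0>p_1>0$ be arbitrary. For all small $\vep$, problem \eqref{BE}--\eqref{BC} has a solution $F^\vep$ such that
$$\sup_x\|F^\vep(x)\|_j\le C_j\quad\text{for all }j,\qquad \int v_1F^\vep\dd v\ge c>0,$$
with constants independent of $\vep$. Every sequence $\vep\to0$ has a subsequence for which there are Maxwellians $\CM_l,\CM_r$ and a point $x_0\in[0,1]$ with the following properties.
\begin{itemize}
\item[(i)] $F^\vep(x)\to\CM_l$ on $(0,x_0)$ and $F^\vep(x)\to\CM_r$ on $(x_0,1)$. Either $\CM_l=\CM_r$, or $\CM_l$ is supersonic and is joined to $\CM_r$ by a standing shock.
\item[(ii)] For $y\in[0,\infty)$, the functions $F^\vep(\vep y,v)$ and $F^\vep(1-\vep y,\mathfrak Rv)$ converge to solutions of \eqref{HS} with $(W,\CM)=(W_0,\CM_l)$ and $(W_1,\CM_r\circ\mathfrak R)$ respectively.
\end{itemize}
All limits hold in $\CS$, locally uniformly in $x$ or $y$.
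\end{theorem}

\begin{remark}
The collision operator is not truncated, and no closeness to equilibrium is assumed. On the other hand, we do not prove uniqueness, and we treat only flows normal to the walls. We also do not prove the two nonexistence statements in Theorem \ref{thm1}(iv). The numbers in Theorem \ref{thm1}(i)--(iii) mark the ranges in which we can verify them by entropy inequalities.
\end{remark}

Let us describe the closest earlier work. The linearized half-space problem was solved by Bardos, Caflisch and Nicolaenko \cite{BCN}, and for all Mach numbers by Coron, Golse and Sulem \cite{CGS}. Ukai, Yang and Yu \cite{UYY} treated the nonlinear problem when the boundary data are close to $\CM$. For a wall Maxwellian at rest, Liu and Yu \cite{LY} analyzed the transition from weak evaporation to weak condensation; see also Bernhoff and Golse \cite{BG}. These nonlinear results are perturbative, as are the steady hydrodynamic limits in \cite{ELM,DLYZ}.

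For large data, Arkeryd and Nouri constructed $L^1$ solutions in a finite slab \cite{AN1}. They also studied the Milne problem and the hydrodynamic limit for a model with a truncated kernel \cite{AN2}. Necessary conditions for \eqref{HS} at large amplitude were obtained by Sone, Takata and Golse \cite{STG} and by Bobylev, Grzhibovskis and Heintz \cite{BGH}. To our knowledge, no existence theorem for \eqref{HS} with a prescribed Mach number was available for hard spheres away from equilibrium.

Our argument turns necessary conditions into existence theorems. We show that all solutions with positive mass and energy fluxes are bounded independently of the length of the slab. A degree argument can then fail only if the wall parameters degenerate or a shock detaches from the wall, and the necessary conditions rule out both. The optical variable and the use of entropy production against concentration at small velocities come from \cite{AN1}. Integration over planes in velocity space goes back to Carleman \cite{Ca}, and to Maslova \cite{Ma} for steady problems. The inequalities of Section \ref{sec5} follow the method of \cite{BGH,STG}.

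Section \ref{sec2} collects the properties of $Q$ that we need. Section \ref{sec3} contains the uniform estimate, and Section \ref{sec4} derives an existence criterion from it. Section \ref{sec5} gives the necessary conditions, and Section \ref{sec6} proves both theorems. The Appendix evaluates the constants used in Section \ref{sec5}.

{\it Notations.} The letters $c,C$ stand for positive constants whose values may change. We write $f_*=f(v_*)$, $r=(|v|^2+|v_*|^2)^{1/2}$, $|f|_{L^2_j}=|\jv^jf|_{L^2(\R^3)}$, and $\int_\pm$ for the integral over $\{\pm v_1>0\}$. For $a>0$ we set
$$
\rho=\int F\dd v,\qquad M_a=\int|v|^aF\dd v,\qquad J_a^\pm=\int_\pm|v_1|^aF\dd v,\qquad J_a=J_a^++J_a^-.
$$
For a Maxwellian $\CN$ we put
$$
H(f|\CN)=f\log(f/\CN)-f+\CN\ge0,\qquad \CR(f|\CN)=\int v_1H(f|\CN)\dd v.
$$
After stretching $x$, we study
\begin{equation}\label{slab}
v_1\pa_xF=Q(F,F)\ \text{ on }[0,L],\qquad F(0,v)|_{v_1>0}=g,\qquad F(L,v)|_{v_1<0}=g.
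\end{equation}
One function $g\in\CS$ thus carries both the \emph{left data} ($v_1>0$) and the \emph{right data} ($v_1<0$). For $L=0$ the solution is $F=g$. Let $\CM$ be a Maxwellian with $u>0$. We say that \emph{$g$ evaporates to $\CM$} if some solution on $[0,\infty)$ has left data $g$ and tends to $\CM$ at $+\infty$. We say that \emph{$\CM$ condenses on $g$} if some solution on $(-\infty,0]$ has right data $g$ and tends to $\CM$ at $-\infty$. The reflection $(x,v)\mapsto(-x,\mathfrak Rv)$ turns the latter problem into \eqref{HS} with $u<0$.

\section{Estimates on collision operators}\label{sec2}
We use two known facts. The first is Carleman's representation \cite{Ca},
\begin{equation}\label{carl}
Q^+(f,g)(v)=Q^+(g,f)(v)=\frac1\pi\int_{\R^3}\frac{f(\zeta)}{|\zeta-v|}\Big(\int_{v+(\zeta-v)^\perp}g\Big)\dd\zeta .
\end{equation}
The second is the smoothing estimate of Bouchut and Desvillettes \cite{BD},
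\begin{equation}\label{BD}
|\nabla_vQ^+(f,f)|_{L^2}\le C|f|^2_{L^2_2}.
\end{equation}

\begin{lemma}\label{lemQ}
We have
\begin{equation}\label{Qinf}
\|Q^+(f,g)\|_0\le C|f|_{L^2_1}|g|_{L^2_1},
\end{equation}
and $Q^+(f,g)$ is continuous for $f,g\in L^2_1$. Let now $F\in\CS$ and $|e|=1$. If $0\le\varphi(\zeta)\le\bar\varphi(\zeta\cdot e,r)$ whenever $|\zeta|\le r$, then
\begin{equation}\label{marg}
\int Q^+(F,F)\varphi\dd v\le\iint FF_*\int_{-r}^r\bar\varphi(t,r)\dd t\dd v\dd v_* .
\end{equation}
The integral of $Q^+(F,F)$ over any plane is at most $\rho^2$. Finally, for $k\ge3$,
\begin{equation}\label{pov}
\int|v|^kQ(F,F)\dd v\le-c_k\rho M_{k+1}+C_kM_2M_{k-1}.
\end{equation}
\end{lemma}
{\bf Proof:} Put $a_f(\omega)=\int_\R|t||f(v+t\omega)|\dd t$. Since $\int_\R\langle v+t\omega\rangle^{-2}\dd t\le\pi$, the Cauchy--Schwarz inequality gives $|a_f|_{L^2(\mathbb S^2)}\le C|f|_{L^2_1}$. In polar coordinates, \eqref{carl} is bounded by a constant times the integral of $a_f(\omega)$ against the mean of $a_g$ on the great circle orthogonal to $\omega$. This mean is a contraction of $L^2(\mathbb S^2)$, which proves \eqref{Qinf}. Continuity follows because $Q^+$ commutes with translations.

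For fixed $v,v_*$, the image of $|v-v_*|\dd\sigma/4\pi$ under $\sigma\mapsto v'\cdot e$ is Lebesgue measure on an interval of length $|v-v_*|$. Since $|v'|\le r$, we get \eqref{marg}. It gives the bound $\rho^2$ for almost every plane normal to $e$, and Fatou's lemma extends the bound to all planes.

Inequality \eqref{pov} is Povzner's. Indeed, $|v'|^2$ is uniformly distributed on a subinterval of $[0,r^2]$ centered at $r^2/2$. By convexity, the mean of $|v'|^k+|v_*'|^k$ is at most $\frac4{k+2}r^k$. The function $|v-v_*|\big(\frac4{k+2}r^k-|v|^k-|v_*|^k\big)$ is at most $-cr^{k+1}$ when one speed is much smaller than the other. When the speeds are comparable, it is at most $Cr^{k+1}$, and $r^{k+1}\le C|v|^{k-1}|v_*|^2$. Integrating against $FF_*$ gives \eqref{pov}.\qed

\medskip
The entropy production is
$$D(F)=\frac1{16\pi}\iiint|v-v_*|(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\dd\sigma\dd v_*\dd v\ge0 .$$
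It vanishes only if $F$ is zero or a Maxwellian \cite[Chapter 3]{CIP}.

\begin{lemma}\label{lemH}
For a solution of $v_1\pa_xF=Q(F,F)$, the fluxes are constant and $\pa_x\CH(F)=-D(F)$. For every Maxwellian $\CN$, the difference $\CR(F|\CN)-\CH(F)$ depends only on $\CN$ and $\Phi(F)$. If $F$ has left data $g$, respectively right data $g$, then for all $x$
\begin{equation}\label{ent}
\CR(F(x)|\CN)\le\int_+v_1H(g|\CN)\dd v,\quad\text{respectively}\quad\CR(F(x)|\CN)\ge-\int_-|v_1|H(g|\CN)\dd v.
\end{equation}
\end{lemma}
{\bf Proof:} The fluxes are constant because $1,v_1,|v|^2$ are collision invariants. Multiply the equation by $\log(F+\delta)$, integrate over $[x_1,x_2]\times\R^3$, and let $\delta\downarrow0$. The transport and loss terms have finite limits by dominated convergence, and the gain term converges monotonically. Thus $Q^+(F,F)\log F$ is integrable, and the usual symmetrization gives the entropy identity. The next assertion holds because $\log\CN$ is a collision invariant. Hence $\CR(F|\CN)$ is nonincreasing. At a wall, \eqref{ent} follows by dropping the outgoing half of the integral.\qed

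\section{Uniform estimates}\label{sec3}
This section is devoted to the following bound.

\begin{proposition}\label{propA}
Let $F$ solve \eqref{slab}, with $\Phi(F)$ in a compact subset of $(0,\infty)^3$. Then
\begin{equation}\label{unif}
\nu_F\ge c,\qquad \sup_x\|F(x)\|_j\le C_j\quad\text{for all }j.
\end{equation}
Each constant depends only on the compact set and on upper bounds for finitely many norms $\|g\|_k$. In particular, it is independent of $L$.
\end{proposition}

By restriction to long intervals, \eqref{unif} also holds for evaporation and condensation layers, with constants depending in addition on the norms of the state at infinity.

Lemmas \ref{lem31}, \ref{lem32} and \ref{lem34} will be needed for the more general equation
\begin{equation}\label{trunc}
v_1\pa_xF+\nu_FF=\chi(v)Q^+(F,F),
\end{equation}
with the boundary conditions of \eqref{slab}. Here $\chi$ is radial and $1$-Lipschitz, with $0\le\chi\le1$. We abbreviate $Q^+=Q^+(F,F)$. For $v_1>0$, Duhamel's formula reads
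\begin{equation}\label{duh}
F(x,v)=g(v)e^{-\frac1{|v_1|}\int_0^x\nu_F}+\int_0^x\frac{1}{|v_1|}e^{-\frac1{|v_1|}\int_{x'}^x\nu_F}\chi(v)Q^+(x',v)\dd x' ,
\end{equation}
and for $v_1<0$ one integrates from $L$ instead. In those three lemmas we assume
\begin{equation}\label{K}
\rho\ge1/K,\qquad J_2\le K,
\end{equation}
and the constants depend on $K$ and on the norms of $g$. In the setting of Proposition \ref{propA}, \eqref{K} holds because $J_2=P$ and $m^2\le\rho P$.

\subsection{Moment estimates}
We use the optical variable $z=\int_0^x\rho\dd x'\in[0,Z]$.

\begin{lemma}\label{lem31}
For every $a>0$,
\begin{equation}\label{MJ}
\sup_zM_a\le C_a\big(1+\sup_zJ_a\big),\qquad \pm\pa_zJ_a^\pm\le C_aM_a .
\end{equation}
\end{lemma}
{\bf Proof:} By symmetry $\int v_\perp F\dd v=0$, so Jensen's inequality gives $\nu_F\ge\rho|v_\perp|$. By \eqref{duh},
$$
F(z,v)\le g(v)+\int_0^Z\frac1{|v_1|}e^{-|v_\perp||z-z'|/|v_1|}\,\frac{Q^+(z',v)}{\rho(z')}\dd z'.
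$$
Let $\delta\le1$ and $\Gamma=\{|v_1|\le\delta|v_\perp|\}$. If $v\in\Gamma$, $|v|\le r$ and $t>0$, then $|v_1|\le\delta r$ and
$$|v|^ae^{-|v_\perp|t/|v_1|}\le C_ae^{-t/2\delta}\min(r,|v_1|/t)^a .$$
Moreover,
$$\int_{|v_1|\le\delta r}\min(r,|v_1|/t)^a\frac{\mathrm dv_1}{|v_1|}\le C_ar^a\log(2+\delta/t),\qquad \frac1\rho\iint r^aFF_*\le C_aM_a.$$
Therefore \eqref{marg} yields
$$
\int_\Gamma|v|^aF\dd v\le C_a+C_a\sup_z M_a\int_0^\infty e^{-t/2\delta}\log(2+\delta/t)\dd t\le C_a+C_a\delta\sup_z M_a.
$$
Outside $\Gamma$ we have $|v|\le2|v_1|/\delta$. Choosing $\delta$ small proves the first inequality. For the second, \eqref{trunc} gives $\pm\pa_zJ_a^\pm\le\rho^{-1}\int_\pm|v_1|^{a-1}Q^+\dd v$, and we apply \eqref{marg} again.\qed

\begin{lemma}\label{lem32}
For every integer $k\ge2$ we have $\sup_zM_k\le C_k$.
\end{lemma}
{\bf Proof:} The case $k=2$ follows from \eqref{K} and \eqref{MJ}. Let $k\ge3$ and $Y=\int v_1|v|^kF\dd v$. Use \eqref{pov}, the bound $\rho\ge1/K$ and the inequality $M_{k-1}\le\delta M_{k+1}+C_\delta M_2$. They give
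$$\pa_zY\le-cM_{k+1}+C\le-c|Y|+C .$$
The boundary conditions give $Y(0)\le C$ and $Y(Z)\ge-C$. Since $Y$ decreases wherever $|Y|$ is large, it follows that $|Y|\le C$. Hence the integral of $M_{k+1}$ over any interval of length at most one is bounded.

By \eqref{MJ}, $J^+_{k+1}(z)\le J^+_{k+1}(z')+C$ whenever $0\le z-z'\le1$. We take $z'=0$ if $z\le1$, and otherwise we average over $z'$. This bounds $J^+_{k+1}$, and $J^-_{k+1}$ is treated in the same way. Now \eqref{MJ} bounds $M_{k+1}$. Finally, $M_3\le M_2+M_4$.\qed

\subsection{Estimate on the density}
The moments above do not exclude a large mass of very slow particles. We show that their collisions with the particles carrying the energy flux would produce too much entropy.

\begin{lemma}\label{lem33}
In the setting of Proposition \ref{propA}, we have $\rho\le C$ and $|\CH(F)|\le C$. Moreover, there is a constant $\eta>0$ such that $\nu_F(x,v)\ge c$ for $v_1\le\eta/2$.
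\end{lemma}
{\bf Proof:} Apply \eqref{ent} with $\CN=\CM_{[1,0,1]}$. This gives $|\CH(F)|\le C$, and hence $\int_0^LD(F)\dd x\le C$. For $V=\{v_1\ge\eta,\ |v|\le1/\eta\}$ we have
$$2E\le\eta M_2+\eta M_4+\eta^{-3}\int_VF\dd v .$$
By Lemma \ref{lem32} we can fix $\eta$ so that $\int_VF\dd v\ge c$ for all $x$. This proves the claim on $\nu_F$.

{\it Step 1.} Let $\Sigma$ be the set of $(v,v_*,\sigma)$ with $v\in V$, $|v_*|\le\eta/10$ and $|\sigma\cdot(v-v_*)|\le\frac12|v-v_*|$. On $\Sigma$, both $v'$ and $v_*'$ are at distance at least $\frac12|v-v_*|$ from $v_*$. Hence $|v'|,|v_*'|\ge\eta/3$. Since $M_2\le C$, the mass of $F$ outside $\{|v|\le\eta/10\}$ is bounded. At points where $\rho$ is large, we thus have
$$
I=\int_\Sigma|v-v_*|FF_*\ge c\rho,\qquad I'=\int_\Sigma|v-v_*|F'F_*'\le C .
$$
For $I'$ we exchanged the velocities before and after the collision. The function $(a-b)\log(a/b)$ is convex and homogeneous of degree one, so $D(F)\ge c(I-I')\log(I/I')$. Hence there is a constant $\Lambda\ge2$ such that $D(F)\ge c\rho\log\rho$ wherever $\rho\ge\Lambda$. It follows that
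\begin{equation}\label{logrho}
\int_{\{\rho\ge\Lambda\}}\log\rho\dd z\le C .
\end{equation}

{\it Step 2.} Let $N=\max_z\max_\pm J^\pm_{1/2}$, and suppose that $N$ is large. By symmetry of the argument we may assume that $N=J^+_{1/2}(z_0)$. By \eqref{MJ}, $\pa_zJ^+_{1/2}\le CN$. So $J^+_{1/2}\ge N/2$ on $[z_0-c_0,z_0]$, with $c_0$ independent of $N$. This interval lies in $[0,Z]$ because $J^+_{1/2}(0)\le C$. On it, H\"older's inequality $J_{1/2}\le\rho^{3/4}P^{1/4}$ gives $\rho\ge cN^{4/3}$. Now \eqref{logrho} bounds $N$, and \eqref{MJ} gives $M_{1/2}\le C$.

{\it Step 3.} By \eqref{marg}, for almost every $v_1$,
$$\int Q^+\dd v_\perp\le\iint\mathbf 1_{\{r\ge|v_1|\}}FF_*\le2\rho M_{1/2}|v_1|^{-1/2}.$$
Let $\delta\le\eta/2$. Then $\nu_F\ge c$ on $\{|v_1|\le\delta\}$, and \eqref{duh} gives
$$\int_{|v_1|\le\delta}F\dd v\le C+C\sqrt\delta\,\sup_x\rho .$$
The remaining mass is at most $P/\delta^2$. Taking $\delta$ small bounds $\rho$.\qed

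\subsection{Weighted $L^\infty$ estimate}
Put $\nu_0=\min(1,\inf_{x,v}\nu_F)$. This number is positive, because $F$ is bounded and $\rho\ge1/K$.

\begin{lemma}\label{lem34}
Assume \eqref{K} and $\rho\le K$. Then $\sup_x\|F(x)\|_j\le C_j\nu_0^{-9}$ for every $j$.
\end{lemma}
{\bf Proof:} Let $j\ge4$ and $A=\sup_x\|F(x)\|_j$. Let $B$ be the supremum of $\int_\Pi F(x)$ over all $x$ and all planes $\Pi\ne\{v_1=0\}$. We have $\jv^j\le C(\langle v'\rangle^j+\langle v_*'\rangle^j)$. Hence \eqref{carl} and Lemma \ref{lem32} give
$$\jv^jQ^+\le CB\int\frac{\langle\zeta\rangle^jF(\zeta)}{|\zeta-v|}\dd\zeta\le CBA^{1/3},$$
where we split the integral at $|\zeta-v|=A^{-1/3}$. By \eqref{duh},
\begin{equation}\label{AB}
A\le C+C\nu_0^{-1}BA^{1/3}.
\end{equation}

To estimate $B$, let $\Pi_i=\Pi\cap\{2^i\le|v_1|<2^{i+1}\}$ and $\omega_i=\int_{\Pi_i}\jv^{-4}$ for $i\in\mathbb Z$. On $\Pi_i$ the kernel in \eqref{duh} is at most $2^{-i}\exp(-\nu_02^{-i-1}|x-x'|)$. Since $\int_\Pi Q^+\le K^2$, we obtain
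$$\int_{\Pi_i}F\le\min\big(C\nu_0^{-1},A\omega_i\big)\le C(A/\nu_0)^{1/2}\omega_i^{1/2}.$$
We claim that $\sum_i\omega_i^{1/2}\le C$, uniformly in $\Pi$. If $v_1$ is constant on $\Pi$, the sum has one term. Otherwise, choose a Euclidean coordinate $\xi$ on $\Pi$ with $|\xi|\le|v|$ and $v_1=\kappa(\xi-d)$, $\kappa>0$. With $\lambda_i=2^i/\kappa$,
$$\omega_i\le C\int_{\lambda_i\le|\xi-d|<2\lambda_i}\langle\xi\rangle^{-3}\dd\xi .$$
This is at most $C\lambda_i\langle d\rangle^{-3}$ if $\lambda_i\le\langle d\rangle/10$, and at most $C\lambda_i^{-2}$ if $\lambda_i\ge10\langle d\rangle$. At most seven indices remain, so the claim holds. Thus $B\le C(A/\nu_0)^{1/2}$, and \eqref{AB} becomes $A\le C+C\nu_0^{-3/2}A^{5/6}$.\qed

\medskip
{\bf Proof of Proposition \ref{propA}:} By Lemmas \ref{lem33} and \ref{lem34}, it suffices to bound $\nu_0$ from below. Suppose that $\nu_0$ is small, and choose $(x,\zeta)$ with $\delta=\nu_F(x,\zeta)\le2\nu_0$. Then $\zeta_1>\eta/2$, so $\int_-|v_1|F\dd v\le\int|v-\zeta|F\dd v=\delta$. By Lemma \ref{lem34},
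$$\int_-|v_1|F\log^+F\dd v\le\delta\log(C\delta^{-9})\le C .$$
The ball $\{|v-\zeta|\le\sqrt\delta\}$ lies in $\{v_1\ge\eta/4\}$ and carries mass at least $\rho-\sqrt\delta\ge c$. By Jensen's inequality,
$$\int_+v_1F\log^+F\dd v\ge c\log(1/\delta)-C .$$
Finally, $F\log^-F\le|v|^2F+Ce^{-|v|^2/2}$. Together these give $\CH(F(x))\ge c\log(1/\delta)-C$. Since $\CH(F)\le C$, we conclude that $\delta\ge c$.\qed

\section{Nonlinear problem in a long slab}\label{sec4}
We say that $(g,\Phi)$ \emph{admits a pair of layers} if there are Maxwellians $\CM_l,\CM_r$ with fluxes $\Phi$ such that
\begin{equation}\label{pair}
g\text{ evaporates to }\CM_l,\qquad \CM_r\text{ condenses on }g,\qquad \CH(\CM_l)\ge\CH(\CM_r).
\end{equation}
All our existence results come from the following criterion.

\begin{proposition}\label{propB}
Let $\CA\subset\R^3$ be bounded and open, and let $(t,a)\mapsto(g_{t,a},\Phi_{t,a})$ be continuous from $[0,1]\times\overline\CA$ to $\CS\times(0,\infty)^3$. Assume:
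\begin{itemize}
\item[(1)] The map $a\mapsto\Phi(g_{0,a})-\Phi_{0,a}$ has exactly one zero $a^0$. It lies in $\CA$, and the map is $C^1$ near $a^0$ with invertible derivative.
\item[(2)] For $a\in\pa\CA$ and $L\ge0$, problem \eqref{slab} with data $g_{0,a}$ has no solution with fluxes $\Phi_{0,a}$.
\item[(3)] For $a\in\pa\CA$ and $t\in[0,1]$, $(g_{t,a},\Phi_{t,a})$ admits no pair of layers.
\end{itemize}
Then for every large $L$ there is $a\in\CA$ such that \eqref{slab} with data $g_{1,a}$ has a solution with fluxes $\Phi_{1,a}$. Moreover, $(g_{1,a},\Phi_{1,a})$ admits a pair of layers for some $a\in\CA$.
\end{proposition}

\subsection{Compactness}
Let $F\in C([0,L];L^2_5)$ be nonnegative, with $|F(x)|_{L^2_5}\le K$ and $\nu_F\ge1/K$. Denote the right side of \eqref{duh} by $G=G(F,g,L,\chi)$, and put $V_\delta=\{|v_1|>\delta,\ |v|<1/\delta\}$.

\begin{lemma}\label{lem41}
We have $G\le g+C\chi$, and $|\pa_xG|\le C_\delta$ on $V_\delta$. The integral term of $G(x)$ is bounded in $H^1(V_\delta)$, and the factor multiplying $g$ is bounded in $W^{1,\infty}(V_\delta)$. These bounds depend only on $K$, $\|g\|_0$ and $\delta$.
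\end{lemma}
{\bf Proof:} The first two bounds follow from \eqref{Qinf} and the equation $v_1\pa_xG+\nu_FG=\chi Q^+$. Since $|\nabla_v\nu_F|\le\rho\le C$, the kernel in \eqref{duh} and its $v$-gradient are at most $C_\delta e^{-c_\delta|x-x'|}$ on $V_\delta$. The remaining bounds follow from this and \eqref{BD}.\qed

\begin{lemma}\label{lem42}
{\rm(a)} Let $F_n$ be solutions satisfying \eqref{unif} uniformly. Suppose that their intervals exhaust $\R$, or exhaust a half-line and share its end point, at which their data converge in $\CS$. Then a subsequence converges in $\CS$, locally uniformly in $x$, to a solution.

{\rm(b)} A solution on a half-line which satisfies \eqref{unif} and has $m>0$ converges in $\CS$ to a Maxwellian at infinity.

{\rm(c)} Let $F_n$ solve \eqref{slab} with $L_n\to\infty$, $g_n\to g$ in $\CS$ and $\Phi(F_n)\to\Phi\in(0,\infty)^3$. Then, along a subsequence, $F_n(\cdot)$ and $F_n(L_n+\cdot)$ converge to a pair of layers for $(g,\Phi)$.
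\end{lemma}
{\bf Proof:} (a) Apply Lemma \ref{lem41} on long intervals. The data at a distant end point contribute an exponentially small term on $V_\delta$. By \eqref{unif}, the complement of $V_\delta$ contributes little to the $L^2_5$ norm. The theorems of Rellich and Ascoli give a subsequence converging in $L^2_5$, locally uniformly in $x$. By \eqref{Qinf}, $Q^+(F_n,F_n)$ and $\nu_{F_n}$ converge locally uniformly in $(x,v)$. The difference of two solutions satisfies
$$(v_1\pa_x+\nu_{F_n})(F_n-F_k)=Q^+(F_n,F_n)-Q^+(F_k,F_k)-(\nu_{F_n}-\nu_{F_k})F_k .$$
Since $\nu_{F_n}\ge c$, the subsequence is uniformly Cauchy for bounded $(x,v)$. By \eqref{unif} it converges in $\CS$, and the limit is a solution.

(b) The function $\CH(F(x))$ is bounded and monotone. So any limit of translates of $F$ towards infinity has constant entropy flux, and hence $D=0$. Such a limit is a Maxwellian independent of $x$, with the fluxes of $F$. There are at most two of these, and $x\mapsto F(x)$ is continuous in $L^2$. Hence only one of them occurs as a limit.

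(c) Combine Proposition \ref{propA} with (a) and (b). The inequality in \eqref{pair} follows from $\CH(F_n(x))\ge\CH(F_n(L_n-x))$ for $x\le L_n/2$.\qed

\subsection{The degree argument}
We use the fixed point index of compact maps on relatively open subsets of a closed convex set in a Banach space \cite[\S12]{GD}. It is invariant under compact homotopies without fixed points on the boundary, it is multiplicative, and a nonzero index gives a fixed point.

\medskip
{\bf Proof of Proposition \ref{propB}:} By (3) and Lemma \ref{lem42}(c), there is $L_0$ such that for $L\ge L_0$, $t\in[0,1]$ and $a\in\pa\CA$, no solution has data $g_{t,a}$ and fluxes $\Phi_{t,a}$. Fix $L_1\ge L_0$. We move $(L,t)$ along the segments from $(0,0)$ to $(L_1,0)$ and then to $(L_1,1)$. By (2), there is no solution with $a\in\pa\CA$ anywhere on this path.

Rescale $[0,L]$ to $[0,1]$. Let $X$ be the cone of nonnegative functions in $C([0,1];L^2_5)$ which depend only on $(x,v_1,|v_\perp|)$. By Proposition \ref{propA} and the bound $\rho\ge m^2/P$, we can choose $K$ so that all solutions along the path lie in
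$$\CU=\big\{F\in X:\ \max_x|F(x)|_{L^2_5}<K,\ \min_x\rho>1/K\big\}.$$
On $\overline\CU$ we have $\nu_F\ge c$, because the $L^2$ bound limits the mass of small balls. Let $\chi_n=\min(1,(n-|v|)_+)$. For $(F,a)\in\overline\CU\times\overline\CA$ define
$$T_n(F,a)=\big(G,\ a-\Phi(G(0))+\Phi_{t,a}\big)\in X\times\R^3,\qquad G=G(F,g_{t,a},L,\chi_n).$$
By \eqref{Qinf} and dominated convergence, $T_n$ is continuous in $(F,a,L,t)$, also at $L=0$. By Lemma \ref{lem41}, its range is relatively compact.

Suppose that $(F_n,a_n)$ is a fixed point of $T_n$ at some point of the path, for infinitely many $n$. Then $F_n$ solves \eqref{trunc}, and Lemma \ref{lem34} bounds $\sup_x\|F_n(x)\|_j$ uniformly in $n$. By Lemma \ref{lem41}, a subsequence converges in $X$. Passing to the limit in \eqref{duh}, we obtain a solution of \eqref{slab} with data $g_{t,a}$ and fluxes $\Phi_{t,a}$. Such a solution lies in $\CU\times\CA$. Hence, for large $n$, the map $T_n$ has no fixed point on the boundary of $\CU\times\CA$, and its index is constant along the path.

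At $L=0$ we have $G=g_{0,a}$. Deforming this component linearly to the constant $g_{0,a^0}$ does not change the fixed points. By (1), the index is therefore $\pm1$. So $T_n$ has a fixed point at $(L_1,1)$, and letting $n\to\infty$ gives the required solution. The last assertion follows from Lemma \ref{lem42}(c) and (3).\qed

\section{Entropy inequalities at the walls}\label{sec5}
Letting $x\to\pm\infty$ in \eqref{ent}, we see that for Maxwellian data $\CN$,
\begin{equation}\label{sign}
\CN\text{ evaporates to }\CM\ \Longrightarrow\ \CR(\CM|\CN)\le0,\qquad \CM\text{ condenses on }\CN\ \Longrightarrow\ \CR(\CM|\CN)\ge0.
\end{equation}
Suppose next that \eqref{slab} has a solution with fluxes $\Phi(\CM)$, whose left and right data are Maxwellians $\CN_0$ and $\CN_1$. Then $\CR(F|\CN_0)\le0\le\CR(F|\CN_1)$. The difference of these two quantities depends on $F$ only through its fluxes, so
\begin{equation}\label{two}
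\CR(\CM|\CN_0)\le\CR(\CM|\CN_1).
\end{equation}
Finally, if the right data of a nonzero solution vanish, the Cauchy--Schwarz inequality at the right wall gives
\begin{equation}\label{CS}
P^2<2mE .
\end{equation}
For the fluxes $\Phi_s$, this means $s^2>1/3$. Below we use the function
$$b(t)=\int_-|v_1|\CM_{[1,t,1]}\dd v=\frac1{\sqrt{2\pi}}\int_0^\infty ye^{-(y+t)^2/2}\dd y\le\frac{e^{-t^2/2}}{\sqrt{2\pi}\,t^2},\qquad t>0 .$$

\begin{lemma}\label{lem51}
Let $0<s\le1$. Then $\CM_s$ does not condense on $0$. If $s^2>1/3$, it does not condense on any $g\le\CM_s^*$.
\end{lemma}
{\bf Proof:} By \eqref{CS} we need only prove the second statement. If $0\le g\le\CM_s^*$, then $H(g|\CM_s^*)\le\CM_s^*$. Also $\CR(\CM_s|\CM_s^*)=-s\Delta(s^2)$ by \eqref{jump}. If $\CM_s$ condensed on $g$, then \eqref{ent} with $\CN=\CM_s^*$ would give
$$\Delta(s^2)\le\frac1s\int_-|v_1|\CM_s^*\dd v=\frac{b(t)}t,\qquad t=\frac{u^*}{\sqrt{\theta^*}}\ge\sqrt3 .$$
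Hence $\Delta(1)\le e^{-3/2}/\sqrt{54\pi}$. This contradicts Lemma \ref{lemA}(a).\qed

\begin{lemma}\label{lem52}
If a Maxwellian at rest evaporates to $\CM_{[\rho,u,\theta]}$, then $u^2<\frac92\theta$.
\end{lemma}
{\bf Proof:} By scaling we may assume that the wall emits $W=\CM_{[1.8,\,0,\,1.21]}$. Take $t=0.7$ and $\CN=\CM_{[1,t,1]}$, and write $m=\rho u$, $\theta=y^2$. Computing the Gaussian moments, we find
$$\CR(\CM_{[\rho,u,\theta]}|\CN)-t=m(\log m-1-\ell)\ge-e^\ell,$$
where
$$\ell=\log u+3\log y+\frac{3-t^2}2-\frac{u^2+5y^2}2+t\Big(u+\frac{y^2}u\Big).$$
If $u^2\ge\frac92y^2$, then $-e^\ell>-0.636$ by Lemma \ref{lemA}(c). But $\int_+v_1H(W|\CN)\dd v-t<-0.645$ by Lemma \ref{lemA}(b). This contradicts \eqref{ent}.\qed

\begin{lemma}\label{lem53}
There is a compact set $\mathcal K\subset(0,\infty)^2$ with the following property. If $0\le w\le s$, $s^2\le9/2$ and $\CM_{[\rho,w,\theta]}$ evaporates to $\CM_s$, then $(\rho,\theta)\in\mathcal K$.
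\end{lemma}
{\bf Proof:} Let $\CN=\CM_{[\rho,w,\theta]}$ and $p=\rho\theta$. Then $p/2\le\int_+v_1^2\CN\dd v\le P\le11/2$. By \eqref{sign},
$$0\ge\CR(\CM_s|\CN)=s\Big(\frac52\log\theta-\log p-\frac52\Big)+\frac{3s+s(s-w)^2+2(s-w)}{2\theta}+\rho w .$$
Therefore $\frac52\log\theta+\frac3{2\theta}-\frac52\le\log p\le\log11$. This bounds $\theta$ and $p$ from above and from below.\qed

\medskip
For subsonic $\CM_s$ we also need the Maxwellians with the same mass and energy fluxes, which form the Fanno line of gas dynamics:
$$\CN_{s,w}=\CM_{[s/w,\,w,\,\theta(w)]},\qquad \theta(w)=\tfrac15(\bar w^2-w^2),\qquad 0<w<\bar w=\sqrt{s^2+5}.$$
With $u^*=(s^2+5)/4s$ we have $s<\bar w/2<u^*$. Also $u^*>\bar w$ if $s^2<1/3$.

\begin{lemma}\label{lem54}
Let $0<s<\sqrt{5/3}$ and $R(w)=\CR(\CM_s|\CN_{s,w})$. Then $R''(s)<0$, and $R(w)<0$ for $0<w<\min(u^*,\bar w)$, $w\ne s$.
\end{lemma}
{\bf Proof:} We have $R(s)=0$ and $R'(w)=\int v_1(\CN_{s,w}-\CM_s)\pa_w\log\CN_{s,w}\dd v$. Only the momentum fluxes of the two Maxwellians differ, so
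$$R'(w)=\frac{4s}{5w}(w-s)(w-u^*)\,\frac{\mathrm d}{\mathrm dw}\frac w{\theta(w)}.$$
The last factor is positive, and both claims follow.\qed

\section{Justification of the boundary conditions}\label{sec6}
\subsection{Knudsen layers}
Fix $0<\bar s<\sqrt{5/3}$, and consider the following two conditions.
\begin{itemize}
\item[(E)] For $1/\sqrt3<s\le\bar s$, no Maxwellian at rest evaporates to $\CM_s^*$.
\item[(C)] For $0<s\le\bar s$, the state $\CM_s$ does not condense on $0$.
\end{itemize}

\begin{proposition}\label{propC}
{\rm(a)} If {\rm(E)} holds, some Maxwellian at rest evaporates to $\CM_{\bar s}$.

{\rm(b)} Let {\rm(C)} hold and let $W$ be a Maxwellian at rest. Then the set of $\alpha\ge0$ such that $\CM_{\bar s}$ condenses on $\alpha W$ is nonempty and compact. Its minimum $\alpha_*$ is positive.

{\rm(c)} If in addition $\bar s^2>1/3$, then $\CM_{\bar s}^*$ condenses on $\alpha W$ for every $\alpha\in[0,\alpha_*)$.
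\end{proposition}
{\bf Proof:} We apply Proposition \ref{propB} three times.

{\it Step 1. The starting point for {\rm(a)} and {\rm(b)}.} Let $\CA=\CA_0\times(0,1)$. Here $\CA_0$ is a bounded open rectangle which contains $(1,1)$ and the set $\mathcal K$ of Lemma \ref{lem53}, and whose closure lies in $(0,\infty)^2$. At $t=0$ we take $s=s_0=\min(\bar s,1/2)$, the fluxes $\Phi_s$, the left data $\CN_0=\CM_{[a_1,s,a_2]}$ and the right data $\CN_1=\CN_{s,w}$. The velocity $w$ is an increasing affine function of $a_3\in[0,1]$, chosen as follows.

For (a), its range is $[s/2,\bar w/2]$. For (b), its range is $[w_0,\bar w]$, where $w_0<s$ is so small that $\int_-v_1^2\CN_{s,w_0}\dd v>3$. At $w=\bar w$ we set the right data equal to $0$, which is their limit in $\CS$. By \eqref{CS}, there is no solution in that case.

Both $\CM_s$ and $\CN_0$ are even in $v_1-s$, so $\CR(\CM_s|\CN_0)=s\int H(\CM_s|\CN_0)\dd v$. This is positive unless $\CN_0=\CM_s$. By \eqref{two} and Lemma \ref{lem54}, a solution with any $L\ge0$ must have $\CN_0=\CN_1=\CM_s$. This gives (2) and the uniqueness in (1).

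To check invertibility, let $q(f)=\int v_1f^2\CM_s\dd v$. Consider a variation of $a$ at the zero, and let $\psi_0,\psi_1$ be the corresponding variations of $\log\CN_0,\log\CN_1$. Then $q(\psi_0)=s\int\psi_0^2\CM_s\dd v$, and $q(\psi_1)$ is $R''(s)$ times the square of the variation of $w$. Put $f=\psi_0$ for $v_1>0$ and $f=\psi_1$ for $v_1<0$. If the variation of the fluxes vanishes, then $\int v_1f\psi_i\CM_s\dd v=0$ for $i=0,1$. Hence
$$q(f)+q(\psi_0)=q(f-\psi_0)\le0\le q(f-\psi_1)=q(f)+q(\psi_1).$$
Since $R''(s)<0$, the variation of $a$ is zero. This proves (1).

{\it Step 2. Proof of {\rm(a)}.} As $t$ increases, we first lower the velocity of the left data from $s_0$ to $0$. We then raise $s$ from $s_0$ to $\bar s$, keeping the fluxes $\Phi_s$ and the right data $\CN_{s,w}$, $w\in[s/2,\bar w/2]$.

Consider any pair of layers along this deformation. We have $\CM_l=\CM_s$, by $s_0^2<1/3$ in the first stage and by (E) in the second. Then $\CM_r=\CM_s$ by \eqref{jump} and \eqref{pair}. Lemma \ref{lem53} gives $(a_1,a_2)\in\CA_0$, while \eqref{sign} and Lemma \ref{lem54} give $w=s$. Thus (3) holds, and Proposition \ref{propB} proves (a).

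{\it Step 3. Proof of {\rm(b)}.} Choose $\alpha_0$ with $\alpha_0\int_-v_1^2W\dd v>3$. We first deform the right data linearly to $(1-a_3)\alpha_0W$. We then raise $s$ to $\bar s$, keeping the fluxes $\Phi_s$ and the left data $\CN_0=\CM_{[a_1,s,a_2]}$.

In any pair of layers we have $\CM_l=\CM_s$. Indeed, $\CR(\CM_s^*|\CN_0)>\CR(\CM_s|\CN_0)\ge0$ whenever $\CM_s^*$ exists, so \eqref{sign} excludes $\CM_s^*$. As before, $\CM_r=\CM_s$ and $(a_1,a_2)\in\CA_0$. The value $a_3=0$ is impossible because $\int_-v_1^2g\dd v\le P<3$. The value $a_3=1$ is impossible by (C). So (3) holds, and the set in (b) is nonempty.

This set lies in $(0,\alpha_0)$, and it remains to show that it is closed in $[0,\infty)$. Let $\alpha_n\to\alpha$ belong to it. By Proposition \ref{propA} and Lemma \ref{lem42}, the corresponding layers converge along a subsequence to a layer with data $\alpha W$, fluxes $\Phi_{\bar s}$ and $\CH\le\CH(\CM_{\bar s})$. By \eqref{jump}, its state at infinity is $\CM_{\bar s}$.

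{\it Step 4. Proof of {\rm(c)}.} Let $s_1=\min(\bar s,1)$ and $s\in[s_1,\bar s]$. We take the fluxes $\Phi_s$ and the left data
$$\CN_0=\CM_s^*\,e^{\psi},\qquad \psi=a_1+a_2v_1+\tfrac12a_3|v|^2,\qquad a\in\CA=\{|a|<\delta\}.$$
Then $\CR(\CM_s^*|\CN_0)=\frac12\int v_1\psi^2\CM_s^*\dd v+O(|a|^3)$. Relative to $\int\psi^2\CM_s^*\dd v$, the form $\int v_1\psi^2\CM_s^*\dd v$ has the eigenvalues $u^*$ and $u^*\pm\sqrt{5\theta^*/3}$; see \cite{CGS}. All three are positive. We fix $\delta$ so that $\CR(\CM_s^*|\CN_0)>0$ for $0<|a|\le\delta$ and $s\in[s_1,\bar s]$.

At $t=0$ we take $s=s_1$ and the right data $\CM_s^*$. Then \eqref{two} forces $a=0$ for every $L\ge0$. The derivative in (1) is the Gram matrix of $1,v_1,|v|^2/2$ for the measure $v_1\CM_s^*\dd v$ on $\{v_1>0\}$. So (1) and (2) hold.

As $t$ increases, we scale the right data down to $0$, then raise $s$ to $\bar s$, and finally scale the right data up to $\alpha W$. The subsonic state $\CM_s$ condenses on none of these data, by Lemma \ref{lem51}, by (C) and by $\alpha<\alpha_*$ respectively. Hence any pair of layers has $\CM_r=\CM_s^*$, and then $\CM_l=\CM_s^*$ by \eqref{jump} and \eqref{pair}. By \eqref{sign}, $a=0$. Thus (3) holds, and the pair of layers at $t=1$ proves (c).\qed

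\medskip
{\bf Proof of Theorem \ref{thm1}:} By Lemma \ref{lem52} and \eqref{conj}, condition (E) holds for $\bar s^2\le19/25$. This covers $\Ma\le2/3$, which means $\bar s^2\le20/27$. By Lemma \ref{lem51}, condition (C) holds for $\bar s\le1$. This means $\Ma\le\sqrt{3/5}$ for $\CM_{\bar s}$, and $\Ma\ge3/\sqrt5$ for $\CM_{\bar s}^*$. The pressure ratio across a shock with upstream Mach number $\Ma$ is $(5\Ma^2-1)/4$. So (i)--(iii) follow from Proposition \ref{propC} by scaling and reflection. The conditional statements in (iv) follow in the same way, except for evaporation at $\Ma=1$.

If there is a supersonic evaporation layer, it has $\Ma^2<2.7$ by Lemma \ref{lem52}, so $\Ma<1.65$. If there is none, let $\bar s\uparrow\sqrt{5/3}$ in Proposition \ref{propC}(a). By Lemma \ref{lem53}, the wall Maxwellians converge along a subsequence. Proposition \ref{propA} and Lemma \ref{lem42} then give a layer with the fluxes of the sonic state. No other Maxwellian has these fluxes, so this layer has $\Ma=1$.\qed

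\subsection{Hydrodynamic limit in the channel}
We consider \eqref{slab} with left data $W_0$ and right data $tW_1$, $0\le t\le1$. Denote these data by $g_t$.

\begin{lemma}\label{lem62}
Let $p_0>p_1$. The fluxes $\Phi\in(0,\infty)^3$ for which $(g_t,\Phi)$ admits a pair of layers for some $t\in[0,1]$ lie in a compact subset of $(0,\infty)^3$.
\end{lemma}
{\bf Proof:} By Lemmas \ref{lem52} and \ref{lem53} and scaling, the density and temperature of $\CM_l$ lie in a compact subset of $(0,\infty)^2$, and its velocity is bounded. Thus
$$m\le C,\qquad p_0/2\le P\le C,\qquad cm\le E\le Cm,\qquad|\CH(\CM_l)|\le Cm .$$
It remains to exclude small values of $m$. The Cauchy--Schwarz inequality at the right wall gives $P\le C(m+t)$. So $t\ge c$ if $m$ is small.

Let $f_0,f_1$ be the values of the two layers at their walls. For a Maxwellian $W$ at rest, $\CR(f|W)-\CH(f)$ is a linear combination of $m$ and $E$. Since $\CH(f_0)\ge\CH(\CM_l)\ge\CH(f_1)$, we get
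$$\int_-|v_1|H(f_0|W_0)\dd v=-\CR(f_0|W_0)\le Cm,\qquad\int_+v_1H(f_1|tW_1)\dd v=\CR(f_1|tW_1)\le Cm .$$
Now use Young's inequality $\lambda f\le H(f|W)+(e^\lambda-1)W$ with $\lambda=\pm\sqrt m\,|v_1|$. It yields
$$|P-p_0|+|P-tp_1|\le C\sqrt m .$$
Hence $p_0-p_1\le C\sqrt m$.\qed

\medskip
{\bf Proof of Theorem \ref{thm2}:} Consider a solution of \eqref{slab} with data $g_0$ and any $L\ge0$. At the left wall we see that $m,E\le C$ and $P\ge p_0/2$. At the right wall we see that $m,E>0$ and that \eqref{CS} holds. So these fluxes also lie in a compact subset of $(0,\infty)^3$. Choose $\CA=(\delta,1/\delta)^3$ containing this set and the set of Lemma \ref{lem62}. Put $g_{t,a}=g_t$ and $\Phi_{t,a}=a$. Then (1)--(3) of Proposition \ref{propB} hold. Taking $L=1/\vep$ gives $F^\vep$ with $m>\delta$, and Proposition \ref{propA} gives the uniform bounds.

Lemma \ref{lem42}(c) provides the subsequence, the states $\CM_l,\CM_r$ and statement (ii). The alternative in (i) follows from \eqref{jump} and \eqref{pair}. By Helly's theorem we may also assume that $\CH(F^\vep(x))$ converges to a nonincreasing function $h(x)$. On $(0,1)$ it satisfies $\CH(\CM_l)\ge h\ge\CH(\CM_r)$.

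Let $x\in(0,1)$ be a continuity point of $h$, and let $x_\vep\to x$. By Lemma \ref{lem42}(a), the solutions $y\mapsto F^\vep(x_\vep+\vep y)$ are relatively compact. Each limit has the constant entropy flux $h(x)$. It is therefore a constant Maxwellian with the limiting fluxes, and by \eqref{jump} it is determined by $h(x)$. It follows that $h$ takes only the values $\CH(\CM_l)$ and $\CH(\CM_r)$ at its continuity points. Since $h$ is monotone, this gives the point $x_0$. Since the sequence $x_\vep$ was arbitrary, the convergence in (i) is locally uniform.\qed

\section{Appendix}
\begin{lemma}\label{lemA}
In the notation of Section \ref{sec5}:
\begin{itemize}
\item[(a)] $\Delta(1)>0.026$ and $e^{-3/2}/\sqrt{54\pi}<0.018$;
\item[(b)] $\int_+v_1H(W|\CN)\dd v-t<-0.645$;
\item[(c)] $e^\ell<0.636$ whenever $u\ge ky>0$, where $k=3/\sqrt2$.
\end{itemize}
\end{lemma}
{\bf Proof:} (a) The two numbers are $\frac32\log2-\frac52\log\frac32=0.02605\ldots$ and $0.01713\ldots$

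(b) With $\rho_w=1.8$, $y_w=1.1$ and $t=0.7$, the left side equals
$$\frac{\rho_wy_w}{\sqrt{2\pi}}\Big(\log\frac{\rho_w}{y_w^3}-3+2y_w^2-ty_w\sqrt{\frac\pi2}+\frac{t^2}2\Big)+b(t)=-0.7884\ldots+0.1428\ldots$$

(c) On the cone $u\ge ky$ we bound $y^2/u$ by $y/k$. This replaces $\ell$ by a strictly concave function. Its critical point $(u,y)=(1.409\ldots,0.808\ldots)$ lies outside the cone, so its maximum over the cone is attained on the ray $u=ky$. There it equals
$$\log k+4\log y+1.255-4.75y^2+0.7(k+k^{-1})y .$$
The maximum of this expression is $-0.4543\ldots$, attained at $y=0.751\ldots$, and $e^{-0.454}<0.636$.\qed

\end{document}
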